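\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem,hyperref}
\setlist[enumerate,1]{label=\upshape(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\coker}{coker}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IP}{\mathbb P}
\newcommand{\IG}{\mathbb G}
\newcommand{\ba}{\mathbf a}

\begin{document}

\title[Minimal regular models of abelian varieties]{Minimal Regular Models of Abelian Varieties and Affine Dynkin Diagrams}
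\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over the fraction field of an excellent Dedekind domain, and suppose that the affine part of every fibre of its N\'eron model has dimension at most one. We prove that $A$, and every torsor under $A$, has a unique minimal model, and that this model is regular. There is no restriction on the dimension, the residue fields or the ramification.

We then extend the Kodaira--N\'eron classification to these models. For $A$ itself, the types of reducible geometric fibres are exactly the irreducible root systems. In characteristics $2$ and $3$ we find characteristic cycles that are not on Kodaira's list.
\end{abstract}

\maketitle

\section{Introduction}

This article is about projective models of degenerating abelian varieties in positive and mixed characteristic. Let $R$ be an excellent Dedekind domain with fraction field $K$, and put $S=\Spec R$. An elliptic curve over $K$ has a unique minimal regular model over $S$, and its smooth locus is the N\'eron model. The fibres were classified by Kodaira \cite{Kod} over the complex numbers and by N\'eron \cite{Ner} in all characteristics.

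For an abelian variety $A$ of dimension $g\ge2$ the N\'eron model $N$ still exists, but much less is known about projective models. A \emph{minimal model} of an $A$-torsor $T$ is a flat projective $S$-scheme with generic fibre $T$, terminal singularities and relatively numerically trivial canonical class. Minimal models are conjectured to exist always. They are known to exist in residue characteristic $0$, and for $g\le 2$ if all residue characteristics exceed $5$; see \cite[(6.4), (16.5)]{Kol} and \cite{BMP}. Even the existence of a regular projective model is open in general. K\"unnemann \cite{Kue} constructed one for semiabelian reduction, and Bellardini and Smeets \cite{BS} for tamely ramified abelian varieties.

For a closed point $s\in S$, let $\delta(s)$ be the dimension of the affine part of the geometric fibre of $N$ at $s$, that is, the sum of the toric and the unipotent rank. We solve both existence problems when $\delta(s)\le1$ for all $s$. This condition holds for all elliptic curves. It also holds for Lagrangian fibrations in codimension one, whose singular fibres were classified by Matsushita \cite{Mat} and by Hwang and Oguiso \cite{HO1,HO2}. Recently, Kim \cite{Kim} classified the fibres of all minimal models with $\delta\le 1$ in residue characteristic $0$, where such models are supplied by the minimal model program.

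Our first result is proved in Section~\ref{sec:construction}.

\begin{theorem}\label{thm:existence}
Assume that $\delta(s)\le 1$ for all closed points $s\in S$. Then every $A$-torsor $T$ has a minimal model $X$, unique up to unique isomorphism. The scheme $X$ is regular, and the action of $A$ on $T$ extends to an action of the identity component $N^0$ on $X$. If $T=A$, then the smooth locus of $X\to S$ is the N\'eron model.
\end{theorem}

The residue fields may be imperfect. For $T=A$ the essential case is that of residue characteristic $2$ or $3$, where $A$ can be wildly ramified. Torsors can be wild in every positive residue characteristic. The bound on $\delta$ is sharp, since for $\delta=2$ there need not be a regular minimal model even in characteristic $0$; see Section~\ref{subsec:sharp}.

For every torsor, we attach to each reducible fibre of $X$ a Cartan matrix of affine type, whose kernel contains the vector of multiplicities (Proposition~\ref{prop:cartan}). For $A$ itself this leads to the following classification.

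\begin{theorem}\label{thm:classification}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field $k$. Assume that $\delta=1$, let $X$ be the minimal model of $A$, and let $\Phi$ be the component group of $N_k$.
\begin{enumerate}
\item Either $X_k$ is integral, or its Cartan matrix is that of the extended Dynkin diagram of an irreducible root system $\Delta$, possibly non-reduced. In the second case the multiplicities and the group $\Phi$ are as in Table~\ref{tab:types}.
\item If the affine part of $N_k^0$ is $\IG_m$, then $\Delta$ is of type $A_l$. If it is $\IG_a$, then $\Delta$ is not of type $A_l$ with $l\ge3$.
\item Every irreducible root system occurs, over every such $R$ and in every dimension $g\ge2$.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\begin{tabular}{l|l|l}
$\Delta$ & multiplicities of the $l+1$ components & $\Phi$\\ \hline
$A_l$, $l\ge1$ & $1,\dots,1$ & $\IZ/(l+1)$\\
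$B_l$, $l\ge3$ & $1,1,2,\dots,2$ (one fork) & $\IZ/2$\\
$C_l$, $l\ge2$ & $1,2,\dots,2,1$ (chain) & $\IZ/2$\\
$BC_l$, $l\ge1$ & $1,2,\dots,2$ (chain) & $0$\\
$D_l$, $l\ge4$ & $1,1,2,\dots,2,1,1$ (two forks) & $\IZ/4$ ($l$ odd), $(\IZ/2)^2$ ($l$ even)\\
$E_6$ & $1,1,1,2,2,2,3$ & $\IZ/3$\\
$E_7$ & $1,1,2,2,2,3,3,4$ & $\IZ/2$\\
$E_8$ & $1,2,2,3,3,4,4,5,6$ & $0$\\
$F_4$ & $1,2,3,4,2$ (chain) & $0$\\
$G_2$ & $1,2,3$ (chain) & $0$
\end{tabular}
\medskip
\caption{The reducible fibres; $l$ is the rank of $\Delta$.}\label{tab:types}
\end{table}

The proofs rest on the fact that all orbits of $N^0$ on a projective model have codimension at most two. Kim \cite[\S2.2]{Kim} used this, in characteristic $0$, to show that a given minimal model is regular and unique. We use it to construct the model. A closed condition that is invariant under $N^0$ can be tested in codimension two. Hence Lipman's resolution of surfaces and Castelnuovo's contraction argument can replace resolution of singularities and the minimal model program in dimension $g+1$.

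Section~\ref{sec:generalities} treats equivariant models and their orbits, and produces a regular model. In Section~\ref{sec:construction} we contract it to the minimal one. Section~\ref{sec:fibres} describes the fibres. In Section~\ref{sec:remarks} we exhibit the new characteristic cycles, compare our results with those of Kim, and comment on larger $\delta$.

\section{Generalities on equivariant models}\label{sec:generalities}

\subsection{Set-up and notation}

We keep $R$, $S$, $A$, $N$ and $T$ as in the introduction. Given a closed point $s$, we write $k$ for its residue field, $G=N^0_{\bar k}$ for the geometric fibre, and $G_{\mathrm{aff}}$ for the largest smooth connected affine subgroup of $G$. Thus $G/G_{\mathrm{aff}}$ is an abelian variety and $\delta(s)=\dim G_{\mathrm{aff}}$. The following is in force until Section~\ref{subsec:sharp}.

\begin{assumption}\label{ass}
We have $\delta(s)\le1$ for every closed point $s\in S$.
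\end{assumption}

A \emph{model} is a flat projective $S$-scheme $X$ with an identification $X_K=T$. It is integral, and its fibres are connected of pure dimension $g$. It is \emph{equivariant} if the action of $A$ extends to $N^0\times_SX\to X$. A closed subset or an ideal sheaf is then called \emph{invariant} if it has the same inverse image under the action and under the projection. A closed subset $Z\subset X_s$ is invariant if and only if $Z_{\bar k}$ is stable under $G(\bar k)$. As $G$ is connected, the irreducible components of an invariant subset are invariant.

The action and the projection are both smooth morphisms. So every construction that commutes with smooth base change respects the action. We use this for normalisations, blow-ups of invariant ideals, Stein factorisations, reduced structures on invariant closed subsets, and for loci such as the non-regular locus $\Sing X$.

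We fix a nowhere vanishing $g$-form on $T$. On a regular model $X$ it is a rational section of $\omega_{X/S}$. We denote its divisor, which is vertical, by $K_X$.

\subsection{Existence of equivariant models}

We use Alexeev's moduli stack of stable semiabelic pairs \cite[Thms.~1.2.16 and 5.7.1]{Ale}. Its objects consist of a semiabelian scheme, a flat projective scheme on which it acts, and a relatively ample divisor. Every torsor under an abelian variety, together with an effective ample divisor, is a point of a component of this stack that is proper over $\IZ$ with finite diagonal.

\begin{prop}\label{prop:equivariant}
The torsor $T$ has an equivariant model.
\end{prop}

\begin{proof}
Choose an effective ample divisor on $T$. The corresponding component of Alexeev's stack receives a finite surjective morphism from a scheme \cite[Thm.~2.7]{EHKV}, and this scheme is proper. By the valuative criterion, we find a finite extension $K'/K$ and, over the normalisation $S'$ of $S$ in $K'$, a semiabelian scheme $\cG$ acting on a flat projective scheme $P$, with generic fibres $A_{K'}$ and $T_{K'}$. Since $R$ is excellent, $S'\to S$ is finite and flat.

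By \cite[7.4/3]{BLR}, $\cG$ is the identity component of the N\'eron model of $A_{K'}$. The N\'eron mapping property gives a homomorphism $N^0\times_SS'\to\cG$. So $N^0$ acts on the projective $S$-scheme $P$, and hence on the projective $S$-scheme $\Hilb^d(P/S)$, where $d=[K':K]$. The fibres of $T_{K'}\to T$ define an equivariant morphism $T\to\Hilb^d(P/S)_K$. It is a proper monomorphism, hence a closed immersion. Its schematic closure is invariant because $N^0$ is flat over $S$.
\end{proof}

\subsection{Orbits}

The proof of the next lemma is a variant of Raynaud's argument for the quasi-projectivity of smooth group schemes; compare \cite[\S6.4]{BLR}.

\begin{lemma}\label{lem:orbits}
Let $X$ be an equivariant model. Every $G$-orbit in $X_{\bar k}$ has dimension at least $g-\delta(s)$. An orbit of dimension $g-1$ is isomorphic to an abelian variety.
\end{lemma}

\begin{proof}
Let $x\in X(\bar k)$, and let $\Sigma$ be the reduced identity component of its stabiliser. It suffices to show that $\Sigma$ is affine. Indeed, then $\Sigma\subset G_{\mathrm{aff}}$. If the orbit has dimension $g-1$, this inclusion is an equality, and the orbit is a quotient of $G/G_{\mathrm{aff}}$ by a finite subgroup scheme.

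As $X$ is flat, there are a discrete valuation ring $R'$ dominating $\cO_{S,s}$, with residue field contained in $\bar k$, and a section of $X_{R'}$ through $x$. Put $\cG=N^0_{R'}$. This is a regular separated scheme with integral special fibre. The orbit map $\varphi\colon\cG\to X_{R'}$ of the section is an isomorphism on generic fibres. Let $M$ be the pull-back under $\varphi$ of an ample line bundle.

Choose an affine open subset $V\subset\cG$ that meets the special fibre. Its complement is the support of an effective Cartier divisor $D$ not containing that fibre. For large $n$, the bundle $M^n(-D)$ has a non-zero section on the generic fibre. After multiplication by a power of a uniformiser, this section extends to $\cG$ and does not vanish identically on the special fibre. We obtain a section $\sigma$ of $M^n$ whose non-vanishing locus $U$ meets the special fibre and lies in $V$. In particular, $U$ is affine.

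Pick $u\in U(\bar k)$. The map $\varphi$ is constant on the coset $u\Sigma$, so $M$ is trivial there and $\sigma$ becomes a function. By Rosenlicht's theorem, $\Sigma$ has a connected closed subgroup $\Sigma'$ such that $\cO(\Sigma')=\bar k$ and $\Sigma/\Sigma'$ is affine. The function $\sigma$ is a non-zero constant on $u\Sigma'$. Hence $u\Sigma'$ is closed in $U_{\bar k}$, and so it is affine. Thus $\Sigma'$ is trivial and $\Sigma$ is affine.
\end{proof}

We call an irreducible invariant closed subset of $X_s$ of dimension $g-1$ a \emph{small orbit}. The local ring of $X$ at its generic point has dimension two. Lemma~\ref{lem:orbits} and Assumption~\ref{ass} give the following.

\begin{cor}\label{cor:small}
An invariant closed subset of $X_s$ of dimension less than $g$ is a finite disjoint union of small orbits. Over $\bar k$, and with its reduced structure, it is a disjoint union of abelian varieties on each of which $G$ acts transitively. If $X_s$ is reducible, then $\delta(s)=1$.
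\end{cor}

\subsection{Resolution of singularities}

Lipman's theorem \cite{Lip}, \cite[Thm.~1.1]{Art} says that an excellent normal scheme of dimension two becomes regular after finitely many repetitions of the following step: blow up the reduced singular locus, then normalise.

\begin{prop}\label{prop:resolution}
The torsor $T$ has a regular equivariant model.
\end{prop}

\begin{proof}
Let $X_0$ be the normalisation of an equivariant model. Let $X_{n+1}$ be the normalisation of the blow-up of $X_n$ in the reduced subscheme $\Sing X_n$. All $X_n$ are equivariant models.

The set $\Sing X_0$ is invariant, has codimension at least two, and lies in finitely many closed fibres. So it is a finite union of small orbits. If $z$ is one of its generic points, the schemes $X_n\times_{X_0}\Spec\cO_{X_0,z}$ form Lipman's sequence for the two-dimensional ring $\cO_{X_0,z}$. For large $n$, the image of $\Sing X_n$ in $X_0$ is therefore an invariant closed subset of $\Sing X_0$ that contains none of these points $z$. It is empty by Corollary~\ref{cor:small}.
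\end{proof}

\section{Construction of the minimal model}\label{sec:construction}

\subsection{Components of a reducible fibre}

In this subsection and the next, $X$ is a regular equivariant model, $X_s$ is a reducible fibre, and $Y$ is one of its irreducible components with the reduced structure. Let $\nu\colon Y^\nu\to Y$ be the normalisation.

\begin{lemma}\label{lem:ruling}
There is an equivariant morphism $q\colon Y^\nu\to B$ with $q_*\cO_{Y^\nu}=\cO_B$, where $B$ is integral, regular, of dimension $g-1$, and finite over a torsor under an abelian variety. The only invariant closed subsets of $B$ are $\emptyset$ and $B$.
\end{lemma}

\begin{proof}
The smooth connected group $N^0_s$ acts trivially on the field $k_1=H^0(Y^\nu,\cO)$, so we may work over $k_1$. By \cite[\S10]{LS}, a proper scheme with $h^0(\cO)=1$ over any field has a universal morphism to a torsor under an abelian variety. This morphism commutes with field extensions and is equivariant for group actions. Let $Y^\nu\to P$ be this morphism, with $P$ a torsor under $J$. Then $N^0_{k_1}$ acts on $P$ through an abelian subvariety $J_1\subset J$, and $\dim J_1\le g-1$ because $\delta(s)=1$.

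We claim that $\dim J_1=g-1$. Put $\bar Y=Y^\nu\otimes_{k_1}\bar k$, and let $Y'$ be the normalisation of $\bar Y_{\mathrm{red}}$. The kernel of the action of $G$ on $Y'$ is affine, by the proof of Lemma~\ref{lem:orbits}. By the theorem of Nishi and Matsumura, in Brion's form for normal quasi-projective varieties \cite[Thm.~2]{Bri}, there is an equivariant morphism $\psi$ from $Y'$ onto a quotient of $G/G_{\mathrm{aff}}$ by a finite subgroup scheme. In characteristic $0$ we have $Y'=\bar Y$, so $\psi$ factors through $P_{\bar k}$. In characteristic $p$ the map $Y'\to\bar Y$ is a finite universal homeomorphism, since $Y^\nu$ is normal. Hence the composite of $\psi$ with a power of the relative Frobenius factors through $\bar Y$, and so through $P_{\bar k}$. In both cases the image in $P_{\bar k}$ of any orbit has dimension at least $g-1$. This proves the claim.

Choose an abelian subvariety $J_2\subset J$ complementary to $J_1$ up to isogeny. Let $Y^\nu\to B\to P/J_2$ be the Stein factorisation. The group acts transitively on $P/J_2$. So every non-empty invariant closed subset of $B$ maps onto $P/J_2$, and therefore equals $B$. In particular $\Sing B=\emptyset$.
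\end{proof}

Let $F$ be the function field of $B$ and let $C$ be the generic fibre of $q$. It is a regular projective curve with $H^0(C,\cO_C)=F$. For a line bundle or a divisor $D$ on $X$, we put
\[
\deg_YD:=\deg_F(D|_C)\in\IZ .
\]
By Lemma~\ref{lem:ruling}, every non-empty invariant closed subset of $Y^\nu$ meets $C$.

\begin{lemma}\label{lem:degrees}
\begin{enumerate}
\item If $Y'\ne Y$ is another component of $X_s$, then $\deg_YY'\ge0$, with equality if and only if $Y\cap Y'=\emptyset$.
\item We have $\deg_YY<0$.
\item There is an integer $c\ge0$, which vanishes if and only if $Y$ is normal, such that
\[
\deg_YK_X+\deg_YY=2h^1(C,\cO_C)-2+c .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $\nu^{-1}(Y')$ is invariant. Part (ii) follows from (i), since $X_s$ is connected and reducible and $\deg_YX_s=0$.

For (iii), note that $Y$ is Gorenstein with $\omega_Y\cong\cO_X(K_X+Y)|_Y$. By duality, the dualising sheaf of $Y^\nu$ is $\mathfrak c\cdot\nu^*\omega_Y$, where $\mathfrak c$ is the conductor ideal. It restricts to $\omega_{C/F}$, which has degree $2h^1(\cO_C)-2$. Let $c$ be the degree of the subscheme of $C$ cut out by $\mathfrak c$. The zero locus of $\mathfrak c$ is invariant, so it is empty if and only if $c=0$.
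\end{proof}

\subsection{A contraction theorem}

We adapt the classical proof of Castelnuovo's theorem \cite[V.5.7]{Har}. The extra ingredient is a small orbit in $Y$, which ensures that the contraction stays projective.

\begin{prop}\label{prop:contraction}
If $\deg_YK_X<0$, then there is a morphism $f\colon X\to X'$ of regular equivariant models which contracts $Y$ to a small orbit and is an isomorphism elsewhere.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:degrees}, we have $\deg_YK_X=\deg_YY=-1$, the scheme $Y$ is normal, and $h^1(\cO_C)=0$. As $C$ carries a line bundle of degree one, $C\cong\IP^1_F$. The sheaves $\cO_Y(-Y)$ and $V=q_*\cO_Y(-Y)$ are linearised. Consider the largest open subset of $B$ over which $V$ is locally free of rank two and $q^*V\to\cO_Y(-Y)$ defines an isomorphism $Y\cong\IP(V)$. It is dense and its complement is invariant, so it is all of $B$.

Let $H$ be an ample divisor on $X$. Put $d=\deg_YH$ and $L=H+dY$. Then $\cO_Y(L)=q^*M$ for a line bundle $M$ on $B$. We show that $M$ is ample. Since $Y$ meets another component, it contains a small orbit $Z$. The map $Z\to B$ is surjective and finite, because its image and the locus of its positive-dimensional fibres are invariant. The bundle $\cO_X(Y)$ is linearised. Its restriction to each abelian variety in $Z_{\bar k}$ is thus translation invariant, and hence numerically trivial. So $L|_Z$ is numerically equivalent to $H|_Z$, and $M$ is ample.

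Next we claim that, for large $n$,
\begin{equation}\label{eq:vanishing}
H^1\bigl(Y,\cO_Y(nH+jY)\bigr)=0\qquad\text{for }0\le j\le nd .
\end{equation}
Write $j=bd+r$ with $0\le r<d$, and put $a=n-b\ge0$. Then $nH+jY=aH+rY+bL$. As $L|_Y$ is nef, Fujita's vanishing theorem \cite[Thm.~1.4.35]{Laz} gives a number $a_0$ such that the group vanishes whenever $a\ge a_0$. Finitely many pairs $(a,r)$ remain. For these, $aH+rY$ has degree $nd-j\ge0$ on the fibres of $q$. So the group equals $H^1(B,q_*\cO_Y(aH+rY)\otimes M^b)$, with $b>n-a_0$. It vanishes for large $n$ by Serre's theorem.

Choose $n$ such that, in addition, $nH$ and $M^n$ are very ample and $H^1(X,\cO_X(nH))=0$. By \eqref{eq:vanishing} and induction on $j$, we get $H^1(X,\cO_X(nH+jY))=0$ for $0\le j\le nd$. Hence $H^0(X,\cO_X(nL))\to H^0(B,M^n)$ is surjective. The sections of $nL$ that come from $nH$ have common zero set $Y$ and embed $X\setminus Y$. So $nL$ is globally generated. Let $f\colon X\to X'$ be the Stein factorisation of the morphism it defines. Then $X'$ is a normal model and $f$ is an isomorphism outside $Y$. On $Y$, the map $f$ is $q$ followed by a closed immersion $B\hookrightarrow X'$, and $f^{-1}(B)=Y$ as sets.

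The composite $N^0\times_SX\to X\to X'$ is constant on the fibres of $\mathrm{id}\times f$. Since $\mathrm{id}\times f$ is proper and $(\mathrm{id}\times f)_*\cO=\cO$, the action descends to $X'$.

It remains to see that $X'$ is regular. For $j\ge0$ we have $q_*\cO_Y(-jY)=\Sym^jV$ and $R^1q_*\cO_Y(-jY)=0$. By the theorem on formal functions, the completed local ring of $X'$ at the generic point of $B$ has a complete filtration whose graded ring is a polynomial ring in two variables over $F$. So this local ring is regular. Thus $\Sing X'$ is a proper invariant closed subset of $B$, and it is empty.
\end{proof}

\subsection{Existence and uniqueness}

\begin{lemma}\label{lem:canonical}
Let $X$ be a regular equivariant model with $\deg_YK_X\ge0$ for all components $Y$ of all reducible fibres. Then $K_X$ is a rational linear combination of fibres.
\end{lemma}

\begin{proof}
We work locally at $s$ and may assume that $X_s$ is reducible. Let $c\in\IQ$ be minimal such that $D=cX_s-K_X$ is effective. Then the support of $D$ is not all of $X_s$. If $D\ne0$, some component $Y$ meets this support without being contained in it. Lemma~\ref{lem:degrees}(i) gives $\deg_YK_X=-\deg_YD<0$, a contradiction.
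\end{proof}

The next proposition is due to Kim in characteristic $0$ \cite[\S2.2]{Kim}, and we follow the same argument.

\begin{prop}\label{prop:unique}
Every minimal model of $T$ is equivariant and regular. If $X$ and $X'$ are two of them, then the identity of $T$ extends to an isomorphism $X\cong X'$.
\end{prop}

\begin{proof}
By a theorem of Koll\'ar \cite[Thm.~17]{Kol}, which holds in all characteristics, every minimal model is equivariant. A terminal scheme is regular in codimension two. So it is regular by Corollary~\ref{cor:small}.

We may assume that $S$ is local. Lemma~\ref{lem:canonical} gives $K_X=cX_s$ and $K_{X'}=c'X'_s$ with $c,c'\in\IQ$. Let $Y'$ be a component of $X'_s$ of multiplicity $m$. Its discrepancy over $X$ is $(c'-c)m$. Since $X$ is regular, this number is non-negative, and it is zero only if $Y'$ is not exceptional over $X$. By symmetry, $c=c'$. Hence the identity of $T$ extends to an isomorphism $X\setminus Z\cong X'\setminus Z'$, with $Z$ and $Z'$ closed of codimension at least two. The smallest such sets are invariant. By Corollary~\ref{cor:small}, they contain no rational curves over any field extension.

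Let $\Gamma$ be the normalisation of the closure of $T$ in $X\times_SX'$. Suppose that $\Gamma\to X$ is not an isomorphism. As $X$ is regular, there is an exceptional divisor $E$, and $E$ is ruled over its image in $X$ by Abhyankar's theorem \cite[VI.1.2]{KolRC}. The image of $E$ in $X'$ lies in $Z'$, so the lines of the ruling are contracted in $X'$ as well. This contradicts the finiteness of $\Gamma\to X\times_SX'$. Thus $\Gamma\cong X$, and likewise $\Gamma\cong X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Start with the model of Proposition~\ref{prop:resolution}, and apply Proposition~\ref{prop:contraction} as long as possible. Only finitely many fibres are reducible, so this stops. By Lemma~\ref{lem:canonical}, the result $X$ is a regular equivariant minimal model. It is unique by Proposition~\ref{prop:unique}.

The last assertion is now a case of \cite[Cor.~2]{Kol}; we recall the argument. Let $T=A$. The N\'eron mapping property gives an equivariant birational morphism $u\colon X^{\mathrm{sm}}\to N$. Since $G$ acts freely on $N_{\bar k}$, every orbit in $X^{\mathrm{sm}}_{\bar k}$ has dimension $g$ and maps bijectively onto a component of $N_{\bar k}$. So $u$ is quasi-finite, and it is an open immersion by Zariski's main theorem. Over a strict henselisation of $S$, every section of the regular scheme $X$ lies in $X^{\mathrm{sm}}$ \cite[3.1/2]{BLR}. Hence the image of $u$ meets every component of every $N_{\bar k}$, and $u$ is surjective.
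\end{proof}

\section{Description of the special fibres}\label{sec:fibres}

\subsection{The Cartan matrix}

Let $X$ be the minimal model of $T$, and let $X_s=\sum_{i=0}^lm_iY_i$ be a reducible fibre. We write $q_i\colon Y_i^\nu\to B^{(i)}$ for the fibration of Lemma~\ref{lem:ruling}, $C^{(i)}$ for its generic fibre, and $\deg_i$ for $\deg_{Y_i}$. Since $\deg_iK_X=0$, Lemma~\ref{lem:degrees} shows that $h^1(\cO_{C^{(i)}})=0$ and that
\begin{equation}\label{eq:self}
\deg_iY_i=\begin{cases}-2&\text{if $Y_i$ is normal,}\\-1&\text{otherwise.}\end{cases}
\end{equation}
In particular, the reduced geometric generic fibre of $q_i$ is a connected union of rational curves. Any other fibration as in Lemma~\ref{lem:ruling} contracts it. So $q_i$ is unique, and automorphisms of $X$ permute the functions $\deg_i$. We define the \emph{Cartan matrix} $\ba=(a_{ij})$ of the fibre by
\[
a_{ij}:=\frac{2\deg_iY_j}{\deg_iY_i}.
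\]

\begin{prop}\label{prop:cartan}
The matrix $\ba$ is an indecomposable generalised Cartan matrix of affine type. The vector $(m_i)$ is a positive integral multiple of the vector of labels of its Dynkin diagram.
\end{prop}

\begin{proof}
The entries are integers by \eqref{eq:self}, and $a_{ii}=2$. For $i\ne j$, Lemma~\ref{lem:degrees} shows that $a_{ij}\le0$, and that $a_{ij}=0$ if and only if $Y_i\cap Y_j=\emptyset$. This condition is symmetric in $i$ and $j$. The matrix is indecomposable because $X_s$ is connected. Finally, $\deg_iX_s=0$ gives $\sum_ja_{ij}m_j=0$ for all $i$. An indecomposable generalised Cartan matrix with a positive null vector is of affine type. Its kernel is then spanned by the vector of labels, which is primitive \cite[Thms.~4.3 and 4.8]{Kac}.
\end{proof}

Every affine diagram has a vertex with label $1$. So the greatest common divisor of the $m_i$ is itself one of the $m_i$. Under Assumption~\ref{ass}, this answers the question in \cite[(6.3)]{Kol} in all characteristics.

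\subsection{The root system}

For the rest of this section, $R$ is a complete discrete valuation ring with uniformiser $\pi$ and algebraically closed residue field $k$, and $T=A$. By Theorem~\ref{thm:existence}, the components of $X_k$ of multiplicity one are the closures of the components of $N_k$. In particular, $X_k$ is integral if it is irreducible. We assume that it is reducible. Then the $m_i$ are equal to the labels, and $|\Phi|$ is the number of vertices with label $1$.

We use the notation of \cite[\S4.8]{Kac}. The extended Dynkin diagram of a reduced root system $\Delta$ is $\Delta^{(1)}$, and that of $BC_l$ is $A_{2l}^{(2)}$.

\begin{prop}\label{prop:root}
The diagram of $\ba$ is the extended Dynkin diagram of an irreducible root system $\Delta$. If $G_{\mathrm{aff}}=\IG_m$, then $\Delta=A_l$. If $G_{\mathrm{aff}}=\IG_a$ and $\Delta=A_l$, then $l\le2$.
\end{prop}

\begin{proof}
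By uniqueness of the minimal model, translations by points of $A(K)$ extend to automorphisms of $X$. The map $A(K)\to\Phi$ is surjective. So the automorphism group of $\ba$ is transitive on the vertices with label $1$. This excludes the other affine diagrams. Indeed, $A_{2l-1}^{(2)}$ with $l\ge 3$ and $D_{l+1}^{(2)}$ with $l\ge 2$ have at least three such vertices and only two automorphisms. The diagrams $E_6^{(2)}$ and $D_4^{(3)}$ have two such vertices and no non-trivial automorphism.

Let $Y_0$ be the closure of $G$. On $G$, the map $q_0$ is equivariant, so it factors through $G/G_{\mathrm{aff}}$. The function field of $B^{(0)}$ is algebraically closed in that of $G$, so $B^{(0)}=G/G_{\mathrm{aff}}$. Hence $C^{(0)}$ is a projective line. The complement of $G$ in it consists of two points if $G_{\mathrm{aff}}=\IG_m$, and of one point if $G_{\mathrm{aff}}=\IG_a$.

Suppose that $\Delta$ is not of type $A$. Then the vertex $0$ has a single neighbour, say $1$, and $m_1=2$. From $\deg_0Y_0+2\deg_0Y_1=0$ and \eqref{eq:self}, we see that $Y_0$ is normal and $\deg_0Y_1=1$. So $X_k$ is regular, and hence smooth, at all points of $C^{(0)}$ but one. As $Y_0\cap X^{\mathrm{sm}}=G$, this forces $G_{\mathrm{aff}}=\IG_a$.

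If $G_{\mathrm{aff}}=\IG_a$, then $Y_0\setminus G$ is a single small orbit. All other components that meet $Y_0$ contain it, so they meet each other. This does not happen in $A_l^{(1)}$ for $l\ge3$.
\end{proof}

\subsection{The component group}

The order of $\Phi$ determines its structure unless $\Delta$ is $A_l$ or $D_l$. For these types we compare $\ba$ with Grothendieck's pairing, as Bosch and Lorenzini \cite{BL} do for Jacobians. A point of $A^\vee(K)$ is an extension of $A$ by $\IG_m$. The obstruction to prolonging it to an extension of $N$ by $\IG_m$ defines a homomorphism
\[
o\colon A^\vee(K)\longrightarrow\Ext^1(\Phi,\IZ)=\Hom(\Phi,\IQ/\IZ).
\]
It is induced by Grothendieck's pairing of the component groups of $A$ and $A^\vee$ \cite[VIII.7, IX.1]{SGA7}. As $k$ is perfect, this pairing is perfect; see \cite{Suz} and the earlier cases cited there. So $o$ is surjective.

\begin{prop}\label{prop:group}
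If $\Delta$ is of type $A_l$ or $D_l$, then $\Phi$ is isomorphic to the quotient $\Lambda$ of the weight lattice by the root lattice.
\end{prop}

\begin{proof}
For a line bundle $M$ on $X$, put $w(M)=(2\deg_iM/\deg_iY_i)_i\in\IZ^{l+1}$. Then $w(\cO_X(Y_j))$ is the $j$-th column of $\ba$. Line bundles on $A$ extend to $X$, uniquely up to vertical divisors. So $w$ induces a homomorphism
\[
\bar w\colon A^\vee(K)\longrightarrow\coker\ba\cong\IZ\oplus\Lambda .
\]
The points of $A^\vee(K)$ that reduce to the identity component form a subgroup of finite index, which is $\ell$-divisible for every prime $\ell$ invertible in $k$. So $\bar w$ takes values in $\Lambda$.

We claim that $\ker\bar w\subset\ker o$. An element of $\ker\bar w$ extends to a line bundle $M$ on $X$ with $w(M)=0$, which we rigidify along the unit section $e$. For $a\in A(K)$, the bundle $t_a^*M\otimes M^{-1}$ is trivial on $A$ and is killed by $w$. It is therefore given by an integral multiple of $X_k$, and so it is trivial.

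Let $\mu$ be the group law of $N$. The bundle $\mu^*M\otimes\mathrm{pr}_1^*M^{-1}\otimes\mathrm{pr}_2^*M^{-1}$ has a unique trivialisation $\tau$ over $A\times A$ compatible with the rigidification. On $\{a\}\times N$ this bundle is trivial, so there $\tau$ is a constant in $K^\times$. The constant is a unit of $R$, as one sees along the section $(a,e)$. Every component of $N_k\times N_k$ meets some $\{a\}\times N$. Hence $\tau$ has neither zeros nor poles on $N\times_RN$. It makes the $\IG_m$-torsor of $M|_N$ into an extension of $N$ by $\IG_m$, because the axioms can be checked on generic fibres. This proves the claim.

Thus $\Hom(\Phi,\IQ/\IZ)$ is a subquotient of $\Lambda$. The order of each of these groups is the number of vertices with label $1$. Hence $\Phi\cong\Lambda$.
\end{proof}

Propositions~\ref{prop:cartan}, \ref{prop:root} and \ref{prop:group} prove parts (i) and (ii) of Theorem~\ref{thm:classification}.

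\subsection{Existence of all types}

We use free quotients of products, as \cite{Mat,HO2,Kim} do in characteristic $0$. Fix an elliptic curve $\cB$ over $R$. If $k$ has characteristic $p>0$, we take the base change along $W(k)\to R$ of the canonical lift of an ordinary elliptic curve. Then $\cB$ contains $\IZ/n$ and $\mu_n$ as closed subgroup schemes, for every $n$.

\begin{proof}[Proof of Theorem~\ref{thm:classification}(iii)]
Taking products with powers of $\cB$, we reduce to $g=2$. Let $E/K$ be an elliptic curve with bad reduction and minimal regular model $\cE$. Let $P\in E(K)$ have order $n$. The group $\IZ/n$ acts freely on $\cE\times_R\cB$, by translation on both factors. The quotient $X$ is regular and projective, and its canonical class is numerically trivial. Its generic fibre is an abelian surface isogenous to $E\times\cB_K$, so $\delta=1$. Thus $X$ is the minimal model.

The quotient map is \'etale. So the labelled intersection graph of $X_k$ is the quotient of that of $\cE_k$ by the translation $t_P$. By Table~\ref{tab:types}, this labelled graph determines $\Delta$. All Kodaira types occur over $K$, so $P=0$ gives the types $A$, $D$ and $E$. For the other types we use the following curves.
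\[
\begin{array}{l|l|l|l|l}
\Delta&E&\text{type of }E&P&n\\ \hline
G_2& y^2+\pi xy+\pi^2y=x^3&\mathrm{IV}^*&(0,0)&3\\
F_4& y^2+\pi xy=x^3+\pi^3x&\mathrm{III}^*&(0,0)&2\\
BC_l& y^2+\pi^lxy+\pi^{l+1}y=x^3+\pi x^2&\mathrm I^*_{2l-1}&(0,0)&4\\
B_l& y^2+\pi xy=x^3+\pi x^2+\pi^lx&\mathrm I^*_{2l-4}&(0,0)&2\\
C_l& y^2+\pi^{\lfloor l/2\rfloor}(x+\pi)y=x(x+\pi)(x-c\pi^{\lceil l/2\rceil})&\mathrm I^*_{l-2}&(-\pi,0)&2
\end{array}
\]
Here $c\in R$ is not congruent to $0$ or $-1$ modulo $\pi$. In every characteristic, Tate's algorithm \cite{Tat} gives the stated types without a change of coordinates. For $C_2$ its cubic $\xi(\xi+1)(\xi-c)$ has distinct roots. In the other cases of the last three rows, the cubic is $\xi^2(\xi+1)$ and $a_6=0$. The type is then $\mathrm I_r^*$ with $r=\min\{2v(a_3)-3,\,2v(a_4)-4\}$.

In each row, all non-zero multiples of $P$ reduce to the singular point of the Weierstrass model. So $\langle P\rangle$ injects into the component group of $E$. In the first three rows it is the whole component group. The quotient graphs are the chains $(1,2,3)$, $(1,2,3,4,2)$ and $(1,2,\dots,2)$, the last with $l+1$ vertices.

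In the fourth row $P$ lies over the double root of the cubic. So it meets one of the two reduced components at the far end of $\mathrm I^*_{2l-4}$. Hence $t_P$ reverses the chain of $2l-3$ double components, and the quotient is $B_l^{(1)}$. In the fifth row $P$ lies over a simple root. Hence $t_P$ preserves each of the $l-1$ double components and exchanges the reduced components in pairs. The quotient is $C_l^{(1)}$.
\end{proof}

\section{Further Remarks}\label{sec:remarks}

\subsection{Characteristic cycles in characteristics 2 and 3}\label{subsec:cycles}

We keep $R$ and $\cB$ as above. A \emph{characteristic cycle} of $X_k$ is an equivalence class of closed points, where two points are equivalent if a chain of rational curves joins them. The notion goes back to Hwang and Oguiso \cite{HO1}. For $T=A$ and $\delta=1$ in characteristic $0$, such a cycle is the support of a Kodaira fibre or an infinite chain \cite{HO1,HO2,Kim}. The diagrams that are not simply laced arise there because one component of $X_k$ contains several components of a cycle. In small characteristic they can also arise through inseparability.

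\begin{prop}\label{prop:exotic}
Let $k$ have characteristic $p\in\{2,3\}$. There is an abelian surface over $K$ with $\delta=1$ whose characteristic cycles are chains of three rational curves, with the outer two disjoint. It is of type $C_2$ for $p=2$, and of type $G_2$ for $p=3$.
\end{prop}

No Kodaira fibre has this shape, as the three components of $\mathrm I_3$ or $\mathrm{IV}$ meet pairwise.

\begin{proof}
Define a curve $\cC$ over $R$ with an action of $\mu_p$ by
\begin{align*}
p=3:&\quad w^3-v^3+\pi wvz+\pi^2z^3=0,&\zeta\cdot(w,z,v)&=(\zeta w,z,\zeta^2v),\\
p=2:&\quad v^2+\pi wvz=w^4+\pi w^2z^2+\pi^2z^4,&\zeta\cdot(w,z,v)&=(\zeta w,z,\zeta v).
\end{align*}
The first curve lies in $\IP^2$ and the second in $\IP(1,1,2)$. In both cases $\cC_K$ is smooth of genus one and contains the point $(1,0,1)$. The group $\mu_p$ acts freely on $\cC_K$, hence by translations. So $X_0=(\cC\times_R\cB)/\mu_p$ is a model of an abelian surface with $\delta\le1$.

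Let $X$ be obtained from $X_0$ by blowing up the reduced singular locus twice. The morphism $X\to\cB'=\cB/\mu_p$ is $\cB$-equivariant. So every non-empty $\cB$-invariant closed subset of $X_k$ maps onto $\cB'_k$. We may therefore check regularity and find the components over the local ring $R'$ of $\cB'$ at the generic point of $\cB'_k$. Let $\kappa$ be its residue field. Over $R'$, the torsor $\cB\to\cB'$ is given by $u^p=t$ for a unit $t$. The class of $t$ in $\kappa$ is not a $p$-th power, because $\cB_k$ is integral. Put $\kappa'=\kappa(t^{1/p})$.

For $p=3$, the chart $z=1$ of $X_0$ over $R'$ is
\[
tw^3-t^2v^3+\pi twv+\pi^2=0 .
\]
The special fibre $w^3=tv^3$ is regular away from the origin, also at infinity, and its normalisation is $\IP^1_{\kappa'}$. Blow up the origin. In the chart $w=vw_1$, $\pi=v\rho$, we get
\[
\rho^2+tv\,(w_1^3-t+\rho w_1)=0 .
\]
The reduced exceptional curve is $\IP^1_\kappa$, and $\pi$ vanishes along it to order $3$. The only singular point, in any chart, is $v=\rho=w_1^3-t=0$. Its tangent cone is a smooth conic over $\kappa'$. So the second blow-up is regular. It adds a component of multiplicity $2$, which separates the other two.

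For $p=2$, the chart $z=1$ is
\[
tv^2+\pi twv=t^2w^4+\pi tw^2+\pi^2 .
\]
The special fibre $v^2=tw^4$ is again regular away from the origin, with normalisation $\IP^1_{\kappa'}$. In the chart $v=wv_1$, $\pi=w\rho$ of the blow-up, we get
\[
tv_1^2+t\rho v_1w=t^2w^2+t\rho w+\rho^2 .
\]
The exceptional curve $\rho^2=tv_1^2$ has multiplicity $1$ and normalisation $\IP^1_{\kappa'}$. It is a Cartier divisor, regular away from the origin of this chart. So that origin is the only singular point. Its tangent cone is a smooth conic over $\kappa$. The second blow-up is regular and adds a component of multiplicity $2$, which separates the other two.

In both cases we have blown up only double points of hypersurfaces in regular schemes of dimension three. So $X\to X_0$ is crepant. As the special fibre of $X_0$ is integral, $K_X$ is a multiple of $X_k$. Hence $X$ is the minimal model. Its special fibre is a chain with multiplicities $(1,2,3)$ for $p=3$, and $(1,2,1)$ for $p=2$.

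Since $\kappa'/\kappa$ is purely inseparable, the generic fibre of each of the three components over $\cB'_k$ is geometrically irreducible, and its reduction over $\bar\kappa$ is rational. By equivariance, the same holds for all closed fibres. Every rational curve in $X_k$ is contracted in $\cB'_k$. So the characteristic cycles are the fibres of $X_k\to\cB'_k$, and these are chains of three rational curves.
\end{proof}

\subsection{Relation to work of Kim}

In characteristic $0$, Kim \cite{Kim} shows that every non-multiple fibre with affine part $\IG_a$ is a quotient of the product of a Kodaira fibre and an abelian variety by a finite abelian group. Kim's types $\mathrm I_r^*/2$ correspond to our $B_l$ and $C_l$. The types $\mathrm I_r^*/4$, $\mathrm{III}^*/2$ and $\mathrm{IV}^*/3$ correspond to $BC_l$, $F_4$ and $G_2$. By Theorem~\ref{thm:classification}, this list of diagrams and component groups is the same in every characteristic. By Proposition~\ref{prop:exotic}, the description by Kodaira fibres does not carry over.

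In characteristic $0$, the results of \cite{Kim} are finer than ours in two respects. They distinguish the integral fibres from each other, and they determine the possible multiplicities of multiple fibres. We do not address these questions in characteristic $p$.

\subsection{Larger affine parts}\label{subsec:sharp}

Let $J$ be a complex abelian surface, and let $A$ be its quadratic twist over $\mathbb C(\!(\pi)\!)$, so that $\delta=2$. The quotient of $J\times\Spec\mathbb C[[\sqrt\pi]]$ by the diagonal involution is a minimal model of $A$. Its special fibre is irreducible of multiplicity two \cite[(20.1)]{Kol}. All minimal models are isomorphic in codimension one, while a regular model of $A$ must have a component of multiplicity one. So $A$ has no regular minimal model, and its N\'eron model is not contained in any minimal model. For $\delta\ge2$ one can thus only hope for minimal models with terminal singularities. Our arguments do not give their existence.

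\end{document}
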